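\documentclass[a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage[fleqn,leqno]{amsmath}
\usepackage{amssymb,amsthm,parskip,hyperref}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{alphatheorem}{Theorem}
\renewcommand\thealphatheorem{\Alph{alphatheorem}}

\newcommand\cA{\mathcal{A}}
\newcommand\cH{\mathcal{H}}
\newcommand\cO{\mathcal{O}}
\newcommand\Db{\mathbf{D}^{\mathrm{b}}}
\newcommand\RR{\mathbf{R}}
\newcommand\mL{\mathrm{L}}
\newcommand\mR{\mathrm{R}}
\newcommand\sL{\mathsf{L}}
\newcommand\sR{\mathsf{R}}
\DeclareMathOperator\Ext{Ext}
\DeclareMathOperator\HH{H}
\DeclareMathOperator\Hom{Hom}
\DeclareMathOperator\RHom{\mathbf{R}Hom}
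\DeclareMathOperator\Spec{Spec}
\DeclareMathOperator\Supp{Supp}

\title{Phantom categories: Serre functors and reconstruction}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that a smooth projective variety of dimension at least~2 with ample canonical bundle can be recovered from the orthogonal to an exceptional collection of vector bundles, provided that the helix of the collection has no forward morphisms and no cycles of first extensions. The same holds for external products of such orthogonals. The points of the variety are found by studying the lowest degree in which one object maps to a high power of the inverse Serre functor applied to another. It follows that $\cO_X^\perp$ determines a canonically polarised variety $X$ whenever $\cO_X$ is exceptional, and that every primary Burniat surface is determined by its quasi-phantom. A primary Burniat surface is even determined by a Gorchinskiy--Orlov phantom, whose Grothendieck group and Hochschild homology are both zero.
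\end{abstract}

\tableofcontents

\section{Introduction}
\label{section:introduction}
By a theorem of Bondal and Orlov, a smooth projective variety whose canonical bundle is ample or anti-ample is determined by its derived category \cite{BO}. The categorical Torelli problem asks whether it is still determined after an exceptional collection has been removed. There are many results of this kind for Fano varieties and for Enriques surfaces, see e.g.~\cite{PS,LNSZ,Ma}. Here we treat the case where the canonical bundle is ample.

In this case the category which remains can be invisible to additive invariants. On the classical Godeaux surface \cite{BGS}, on Burniat surfaces \cite{AO}, on the Beauville surface \cite{GS} and on Keum's fake projective planes \cite{GKMS} there are exceptional collections whose orthogonal has zero Hochschild homology. We refer to such orthogonals as \emph{quasi-phantoms}. \emph{Phantoms}, for which the Grothendieck group vanishes too, were first constructed by Gorchinskiy--Orlov \cite{GO} and by B\"ohning--Graf von Bothmer--Katzarkov--Sosna \cite{BGKS}.

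To be concrete, let $S$ be a primary Burniat surface. Alexeev and Orlov give a semiorthogonal decomposition
\begin{equation}
  \Db(S)=\langle\cA_S,E_1,\ldots,E_6\rangle,
\end{equation}
and show that the category generated by the $E_i$ is the same throughout the 4-dimensional family. They conclude that the moduli of $S$ are hidden in $\cA_S$ together with the gluing functor. This leaves the question whether $\cA_S$ suffices on its own. Kuznetsov proved an infinitesimal version: $S$ and $\cA_S$ have the same formal deformation space \cite{Kuz}. We are not aware of an earlier global result for a (quasi-)phantom on a variety of general type.

Our first result gives such a statement in every dimension. Extend an exceptional collection of vector bundles $E_1,\ldots,E_r$ on $X$ to a sequence indexed by $\mathbb{Z}$, by setting $E_{j+r}=E_j\otimes\omega_X^{-1}$. We call the collection \emph{sparse} if $\Hom(E_i,E_j)=0$ for all $i<j$, and there is no infinite sequence $j_0<j_1<\ldots$ with $\Ext^1(E_{j_a},E_{j_{a+1}})\neq0$ for all $a$.

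\begin{alphatheorem}
  \label{theorem:A}
  Let $X$ and $Y$ be smooth complex projective varieties of dimension at least~2 with ample canonical bundles. Let $\cA_X\subset\Db(X)$ and $\cA_Y\subset\Db(Y)$ be the orthogonals to sparse exceptional collections. If there is a $\mathbb{C}$-linear exact equivalence $\cA_X\cong\cA_Y$, then $X\cong Y$.

  The same is true when $X$ and $Y$ are products of such varieties, and $\cA_X$ and $\cA_Y$ are the external products of such orthogonals on the factors.
\end{alphatheorem}

No genericity assumption is needed, and the equivalence is not required to be of Fourier--Mukai type. Sparseness is the version, for the entire helix, of two conditions which Kuznetsov imposes on a single turn of it in \cite[\S5]{Kuz}.

Bondal and Orlov recognise skyscraper sheaves by their invariance under the Serre functor. This does not work in $\cA_X$, because the projection $P_x\in\cA_X$ of $\cO_x$ is no longer invariant. Instead we use the asymptotics of the functor $T=\mathrm{S}_{\cA_X}^{-1}[\dim X]$. The next statement is part of Theorem~\ref{theorem:asymptotics}.

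\begin{alphatheorem}
  \label{theorem:B}
  Let $\cA_X$ be as in Theorem~\ref{theorem:A}. For all $A,B\in\cA_X$ the limit
  \begin{equation}
    \nu(A,B)=\lim_{m\to\infty}\inf\{i\mid\Hom^i(A,T^mB)\neq0\}
  \end{equation}
  exists in $\mathbb{Z}\cup\{\infty\}$, and
  \begin{equation}
    \label{equation:min-formula}
    \nu(A,B)=\min_{x\in X}\bigl(\nu(A,P_x)+\nu(P_x,B)\bigr).
  \end{equation}
\end{alphatheorem}

Once the dimension is known, $\nu$ only depends on the category. Comparing the formulas \eqref{equation:min-formula} for two varieties then matches up their points. The growth rates of the extremal degrees of $\Hom^\bullet(A,\mathrm{S}^mB)$ are the Serre dimensions of \cite{EL}, computed for residual categories of complete intersections in \cite{KP}. What we use is the constant term. Projections of skyscraper sheaves to a phantom were studied earlier by Mattoo \cite{Mattoo}, for Krah's example \cite{Krah}.

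Sparseness can often be read off from numerical data, which leads to the following applications.

\begin{alphatheorem}
  \label{theorem:C}
  \leavevmode
  \begin{enumerate}
    \item A smooth complex projective variety $X$ of dimension at least~2, with $\omega_X$ ample and $\cO_X$ exceptional, is determined among such varieties by $\cO_X^\perp$.
    \item Primary Burniat surfaces with equivalent Alexeev--Orlov quasi-phantoms are isomorphic.
    \item Let $V$ be the Beauville surface, and $\cA_V$ the quasi-phantom of Example~\ref{example:beauville}. If $S$ and $S'$ are primary Burniat surfaces such that the Gorchinskiy--Orlov phantoms $\cA_S\boxtimes\cA_V$ and $\cA_{S'}\boxtimes\cA_V$ are equivalent, then $S\cong S'$.
  \end{enumerate}
\end{alphatheorem}

Not all known phantoms satisfy our hypotheses. We list what is left out in Remark~\ref{remark:limits}.

Section~\ref{section:preliminaries} collects what we need about helices, mutations and Serre vanishing. Theorem~\ref{theorem:B} is proved in Section~\ref{section:powers}, and Theorem~\ref{theorem:A} is deduced from it in Section~\ref{section:reconstruction}. The applications are in Section~\ref{section:applications}.

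\section{Preliminaries}
\label{section:preliminaries}
We start by setting up the functors that will be iterated, and record some standard vanishing results in the form in which we use them.

\paragraph{Conventions}
Varieties are connected and defined over $\mathbb{C}$, and points are closed points. Tensor products, duals $(-)^\vee$ and restrictions of complexes are derived. We write $\Hom^i(F,F')=\Hom(F,F'[i])$. For a complex $C$ of vector spaces, $\inf C$ is the lowest degree in which it has cohomology, with $\inf0=\infty$.

\subsection{Sparse collections}
Let $Z$ be a smooth projective variety of dimension at least~2 with $\omega_Z$ ample, and let $E_1,\ldots,E_r$ be an exceptional collection of vector bundles, with $r\geq1$. Its \emph{helix} $(E_j)_{j\in\mathbb{Z}}$ is defined by $E_{j+r}=E_j\otimes\omega_Z^{-1}$.

\begin{definition}
  A \emph{chain} is a finite or infinite sequence $j_0<j_1<\ldots$ such that $\Ext^1(E_{j_a},E_{j_{a+1}})\neq0$ for every $a$. The collection is \emph{sparse} if $\Hom(E_i,E_j)=0$ for all $i<j$ and every chain is finite.
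\end{definition}

If the collection is sparse, then so is the dual collection $E_r^\vee,\ldots,E_1^\vee$, whose helix is $(E_{r+1-j}^\vee)_j$. This follows from the next lemma.

\begin{lemma}
  \label{lemma:chains}
  For a sparse collection there is an integer $w$ such that $j_p-j_0\leq w$ for every chain $j_0<\ldots<j_p$.
\end{lemma}

\begin{proof}
  The members of a chain are distinct modulo $r$, since otherwise periodicity produces an infinite chain. Hence $p<r$. As $\dim Z\geq2$, Serre duality and Serre vanishing give $\Ext^1(E_i,E_j)=0$ for $j-i\gg0$, so the steps are bounded too.
\end{proof}

\subsection{Mutations and the Serre functor}
From now on $X=X_1\times\cdots\times X_s$, where each $X_u$ is smooth and projective of dimension $d_u\geq2$, has ample canonical bundle, and is equipped with a sparse collection of length $r_u$ with helix $(E_{u,j})_j$. The reader may want to take $s=1$ at first. We put $d=\dim X$ and $\omega=\omega_X$.

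For $I\subset\{1,\ldots,s\}$ let $X_I=\prod_{u\in I}X_u$, let $d_I=\dim X_I$, and let $p_I$ be the projection from $X$ which forgets the factors in $I$. For $j\in\mathbb{Z}^I$ let $E_j=\boxtimes_{u\in I}E_{u,j_u}$.

The objects $E_{u,j}\boxtimes(-)$ form an admissible subcategory of $\Db(X)$. We denote the left and right mutations through it by $\mL_{u,j}$ and $\mR_{u,j}$. There is a functorial triangle
\begin{equation}
  \label{equation:mutation}
  \Gamma_{u,j}F\to F\to\mL_{u,j}F\xrightarrow{+1},
  \qquad
  \Gamma_{u,j}F=E_{u,j}\boxtimes\RR p_{\{u\},*}(E_{u,j}^\vee\otimes F).
\end{equation}
We will use the following standard properties.
\begin{itemize}
  \item The functor $\mR_{u,j}$ is left adjoint to $\mL_{u,j}$, and the map $F\to\mL_{u,j}F$ corresponds under this adjunction to the natural map $\mR_{u,j}F\to F$.
  \item These functors act on the $u$th factor only. In particular they commute for different values of $u$.
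  \item The object $(\mL_{u,j}F)^\vee$ is the right mutation of $F^\vee$ through $E_{u,j}^\vee\boxtimes(-)$.
\end{itemize}

Let $\cA=\cA_X$ be the admissible subcategory of those $F$ with $\Gamma_{u,j}F=0$ for all $u$ and $1\leq j\leq r_u$. For $k\in\mathbb{Z}$ put
\begin{equation}
  \sL_k=\prod_{u=1}^s\mL_{u,kr_u+1}\circ\cdots\circ\mL_{u,(k+1)r_u},
\end{equation}
and let $\sR_k$ be its left adjoint. Then $\sL_0$ is left adjoint to the inclusion of $\cA$. Since $\Db(X)$ is generated by external products, $\cA$ is the external product of the categories $\langle E_{u,1},\ldots,E_{u,r_u}\rangle^\perp$. Twisting by $\omega^{-1}$ identifies $\cA$ with the external product of the left orthogonals, so the choice of side plays no role.

The inverse Serre functor of $\cA$ is $\sL_0(-\otimes\omega^{-1})[-d]$. We put $T=\mathrm{S}_\cA^{-1}[d]$. As $\sL_k(F\otimes\omega^{-k})\cong\sL_0(F)\otimes\omega^{-k}$, we have
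\begin{equation}
  \label{equation:powers}
  T^m\sL_0F\cong\sL_0\sL_1\cdots\sL_m(F\otimes\omega^{-m})
\end{equation}
for $m\geq0$. For $A,B\in\cA$, $n\geq1$ and $x\in X$ we set
\begin{equation}
  A_n=\sR_{n-1}\cdots\sR_0A,\qquad B^n=\sL_{1-n}\cdots\sL_0B,\qquad P_x=\sL_0\cO_x.
\end{equation}
We trivialise the fibre of $\omega$ at each point. Then \eqref{equation:powers} and adjunction give
\begin{equation}
  \label{equation:point-pairings}
  \begin{aligned}
    \RHom(A,T^{n-1}P_x)&\cong\RHom(A_n,\cO_x),\\
    \RHom(P_x,T^{n-1}B)&\cong\RHom(\cO_x,B^n),
  \end{aligned}
\end{equation}
and, for $m\geq2n$,
\begin{equation}
  \label{equation:middle}
  \RHom(A,T^mB)\cong\RHom\bigl(A_n,\sL_n\cdots\sL_{m-n}(B^n\otimes\omega^{-m})\bigr).
\end{equation}

The next lemma is the bar-type expansion which also underlies the spectral sequence in \cite{Kuz}.

\begin{lemma}
  \label{lemma:expansion}
  Let $a\leq b$ and $F\in\Db(X)$. The cone of $F\to\sL_a\cdots\sL_bF$ is an iterated extension of objects
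  \begin{equation}
    \bigl(E_j\boxtimes\RR p_{I,*}(E_k^\vee\otimes F)\bigr)\otimes C[|I|].
  \end{equation}
  Here $I\neq\emptyset$, the indices satisfy $ar_u<j_u\leq k_u\leq(b+1)r_u$ for $u\in I$, and $C$ is a complex of vector spaces with $\inf C\geq0$.
\end{lemma}

\begin{proof}
  Apply \eqref{equation:mutation} to every mutation in the composition. The cone is then an iterated extension of the objects obtained from $F$ by applying, for each $u$, a functor $\Gamma_{u,i_1}\cdots\Gamma_{u,i_p}[p]$ with $i_1<\ldots<i_p$, where $p>0$ for at least one $u$. Let $I$ be the set of those $u$, and put $j_u=i_1$ and $k_u=i_p$. We get the stated form, with $C$ the tensor product of all the complexes $\RHom(E_{u,i_c},E_{u,i_{c+1}})[1]$. These lie in degrees $\geq0$ by sparseness.
\end{proof}

\begin{corollary}
  \label{corollary:points}
  There is an integer $a_0$ with the following property. Let $F$ be a skyscraper sheaf $\cO_{x'}$, or $\omega^a$ with $a\geq a_0$. Then for all $x\in X$ and $m\geq0$ the natural map
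  \begin{equation}
    \Hom^i(F,\cO_x)\to\Hom^i(\sL_0F,T^mP_x)
  \end{equation}
  is an isomorphism for $i\leq0$.
\end{corollary}

\begin{proof}
  The target is $\Hom^i(F,\sL_0\cdots\sL_m\cO_x)$. By the K\"unneth formula we can assume that $s=1$. By Lemma~\ref{lemma:expansion} the cone of the map of complexes is an iterated extension of complexes $\RHom(F,E_j)\otimes C[1]$ with $j\geq1$ and $\inf C\geq0$. For suitable $a_0$, all the $\RHom(F,E_j)$ are concentrated in degree $d\geq2$. So the cone lies in degrees $\geq1$.
\end{proof}

\subsection{Serre vanishing}
Recall that for a bounded complex $F$ and a point $x$, Nakayama's lemma gives
\begin{equation}
  \label{equation:nakayama}
  -\inf\RHom(F,\cO_x)=\sup\{i\mid x\in\Supp\cH^i(F)\}.
\end{equation}
If this number is an integer $t$, then $\Hom^{-t}(F,\cO_x)$ is dual to the fibre of $\cH^t(F)$ at $x$.

\begin{lemma}
  \label{lemma:serre}
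  Let $Z=\prod_vZ_v$ and $W$ be smooth projective varieties, with ample line bundles $M_v$ on $Z_v$ and $H$ on $W$. Let $q\colon Z\times W\to W$ be the projection, and let $F\in\Db(Z\times W)$. Write $F(a)=F\otimes\bigotimes_vM_v^{a_v}$.
  \begin{enumerate}
    \item If all $a_v$ are sufficiently large, then $\cH^i(\RR q_*F(a))\cong q_*\cH^i(F(a))$ for all $i$.
    \item There is an $m_0$ such that $\cH^i(\RR q_*F(a))\otimes H^m$ has no higher cohomology, for all $i$, all $m\geq m_0$ and all $a$ with non-negative entries.
  \end{enumerate}
\end{lemma}

\begin{proof}
  The first part is relative Serre vanishing for a product. For the second, let $\widetilde{Z}$ be the product of the total spaces of the $M_v^{-1}$. It is proper over the spectrum of the finitely generated ring $R=\HH^0(\widetilde{Z},\cO)$. Pulling $F$ back to $\widetilde{Z}\times W$ and pushing it forward to $\Spec R\times W$, we see that $\bigoplus_{a\geq0}\cH^i(\RR q_*F(a))$ underlies a coherent sheaf on $\Spec R\times W$. Now apply Serre vanishing to the projective morphism $\Spec R\times W\to\Spec R$.
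\end{proof}

\begin{lemma}
  \label{lemma:composition}
  Let $F,F'\in\Db(X)$ and $x\in X$, and assume that $a=\inf\RHom(F,\cO_x)$ and $b=\inf\RHom(\cO_x,F')$ are finite. Then for $m\gg0$ the composition map
  \begin{equation}
    \Hom^a(F,\cO_x)\otimes\Hom^b(\cO_x,F'\otimes\omega^{-m})\to\Hom^{a+b}(F,F'\otimes\omega^{-m})
  \end{equation}
  is injective.
\end{lemma}

\begin{proof}
  The top cohomology of $F|_x$ is $\Hom^a(F,\cO_x)^*$, in degree $-a$. By Serre duality the top cohomology of $F'^\vee|_x$ is $\Hom^b(\cO_x,F')^*$, in degree $d-b$. Put $F''=F\otimes F'^\vee\otimes\omega^{m+1}$ and $i=d-a-b$. Then $\HH^i(F''|_x)$ is the tensor product of these two spaces, and it is the fibre of $\cH^i(F'')$ at $x$. The Serre dual of the composition map is the restriction $\HH^i(X,F'')\to\HH^i(F''|_x)$. For $m\gg0$ we have $\HH^i(X,F'')=\HH^0(X,\cH^i(F''))$ and $\cH^i(F'')$ is globally generated, so the restriction is surjective.
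\end{proof}

\section{Powers of the Serre functor}
\label{section:powers}
This section contains the proof of Theorem~\ref{theorem:B}, in a stronger form. By \eqref{equation:middle} there is a map
\begin{equation}
  \rho_{n,m}\colon\RHom(A_n,B^n\otimes\omega^{-m})\to\RHom(A,T^mB)
\end{equation}
for $m\geq2n$, which is natural in $A$.

\begin{theorem}
  \label{theorem:asymptotics}
  Let $A,B\in\cA$.
  \begin{enumerate}
    \item The limit $\nu(A,B)=\lim_{m\to\infty}\inf\RHom(A,T^mB)$ exists in $\mathbb{Z}\cup\{\infty\}$.
    \item We have $\nu(A,B)=\min_{x\in X}\bigl(\nu(A,P_x)+\nu(P_x,B)\bigr)$.
    \item Assume that this minimum is finite and attained at $x$. Put $a=\nu(A,P_x)$ and $b=\nu(P_x,B)$. Then for $n\gg0$, every $m$ sufficiently large with respect to $n$, and every non-zero $\beta\in\Hom^b(\cO_x,B^n)$, the map
      \begin{equation}
        \Hom^a(A_n,\cO_x)\to\Hom^{a+b}(A,T^mB),\qquad\alpha\mapsto\rho_{n,m}(\beta\circ\alpha)
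      \end{equation}
      is injective.
  \end{enumerate}
\end{theorem}

The difficulty is that $A_n$ and $B^n$ do not stabilise: each mutation adds new terms, and these can cancel old ones. In Section~\ref{subsection:stabilisation} we find a numerical quantity which decreases under mutation, and show that its limit is detected by a point of $X$. In Section~\ref{subsection:lowest-degree} we show that this limit computes $\nu(A,B)$.

\subsection{Stabilisation under mutations}
\label{subsection:stabilisation}
Fix $A,B\in\cA$. We treat them together by considering $G=A\boxtimes B^\vee$ on $X\times X$. Write $X\times X=\prod_{v=1}^{2s}Z_v$ with $Z_u=Z_{u+s}=X_u$, and put $d_{u+s}=d_u$ and $r_{u+s}=r_u$. We give $Z_u$ the helix $(E_{u,j})_j$, and $Z_{u+s}$ the dual helix $E_{u+s,j}=E_{u,r_u+1-j}^\vee$. For $N\in\mathbb{N}^{2s}$, which we call a \emph{stage}, put
\begin{equation}
  G_N=\Bigl(\prod_{v=1}^{2s}\mR_{v,N_v}\circ\cdots\circ\mR_{v,1}\Bigr)G.
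\end{equation}
Stages are ordered coordinatewise. For the stage $N(n)=(nr_v)_v$ we have
\begin{equation}
  G_{N(n)}\cong A_n\boxtimes(B^n)^\vee.
\end{equation}

\begin{definition}
  A \emph{probe} at stage $N$ is a tuple $z=(z_v)_v$, where each $z_v$ is either a point of $Z_v$ or an integer greater than $N_v$. We attach to it the object $\cO_z=\boxtimes_v\cO_{z_v}$, where $\cO_{z_v}$ is the skyscraper sheaf in the first case, and $E_{v,z_v}[d_v]$ in the second. Its \emph{height} and its \emph{cost} are
  \begin{equation}
    h_N(z)=-\inf\RHom(G_N,\cO_z),\qquad c(z)=\sum_{u=1}^sc_u(z),
  \end{equation}
  where $c_u(z)=0$ if $z_u$ and $z_{u+s}$ are the same point of $X_u$, and $c_u(z)=d_u-1$ otherwise. Finally
  \begin{equation}
    \lambda_N=\sup_z\bigl(h_N(z)-c(z)\bigr),
  \end{equation}
  the supremum being taken over all probes at stage $N$. A probe attaining it is \emph{extremal} at stage $N$.
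\end{definition}

We have $\lambda_N<\infty$, because $G_N$ is bounded and $\cO_z$ is a sheaf shifted by at most $2d$. When $v$ is fixed, $z[y]$ denotes the tuple obtained from $z$ by replacing $z_v$ with $y$.

Let $N'$ be obtained from $N$ by increasing $N_v$ by one, and put $j=N_v+1$. If $z$ is a probe at stage $N'$, then $z$ and $z[j]$ are probes at stage $N$. Applying $\RHom(G_N,-)$ to the triangle \eqref{equation:mutation} for $\cO_z$ gives
\begin{equation}
  \label{equation:step}
  \RHom(G_N,\cO_{z[j]})\otimes K\to\RHom(G_N,\cO_z)\to\RHom(G_{N'},\cO_z)\xrightarrow{+1},
\end{equation}
where $K=\RHom(E_{v,j},\cO_{z_v})[-d_v]$ and the first map is composition.

\begin{lemma}
  \label{lemma:step}
  We have $\lambda_{N'}\leq\lambda_N$. If these numbers are equal and finite, then the following hold for every probe $z$ at stage $N'$.
  \begin{enumerate}
    \item If $z$ is extremal at stage $N$, with height $h$, then $\Hom^{-h}(G_N,\cO_z)\to\Hom^{-h}(G_{N'},\cO_z)$ is injective. In particular $z$ is extremal at stage $N'$.
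    \item If $z$ is extremal at stage $N'$ but not at stage $N$, then $z[j]$ is extremal at stage $N$. If moreover $z_v$ is an integer, then $\Ext^1(E_{v,j},E_{v,z_v})\neq0$.
  \end{enumerate}
\end{lemma}

\begin{proof}
  Put $\kappa=\inf K-1$. If $z_v$ is a point, then $\kappa=d_v-1$. If $z_v$ is an integer, then $K=\RHom(E_{v,j},E_{v,z_v})$, so that $\kappa\geq0$ by sparseness, and $c(z[j])=c(z)$. In both cases $c(z[j])-\kappa\leq c(z)$, and hence
  \begin{equation}
    \label{equation:inequalities}
    h_N(z[j])-\kappa\leq\lambda_N+c(z[j])-\kappa\leq\lambda_N+c(z).
  \end{equation}
  On the other hand \eqref{equation:step} gives $h_{N'}(z)\leq\max\{h_N(z),h_N(z[j])-\kappa\}$. This proves that $\lambda_{N'}\leq\lambda_N$.

  By \eqref{equation:inequalities} the first term of \eqref{equation:step} lies in degrees $>-\lambda_N-c(z)$, which gives the first assertion. In the situation of the second assertion, both inequalities in \eqref{equation:inequalities} are equalities. So $z[j]$ is extremal, and $\kappa=0$ if $z_v$ is an integer.
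\end{proof}

Put $\lambda=\inf_N\lambda_N$. If $\lambda$ is finite, then $\lambda_N=\lambda$ at all sufficiently large stages. In the next two statements we assume that $\lambda$ is finite, and we only consider stages with $\lambda_N=\lambda$.

\begin{lemma}
  \label{lemma:point-probe}
  At some stage there is an extremal probe all of whose coordinates are points.
\end{lemma}

\begin{proof}
  Let $\mu_N$ be the largest number of integer coordinates of an extremal probe at stage $N$. By Lemma~\ref{lemma:step}(2) it is non-increasing in $N$. Choose $N^0$ such that $\mu_N$ has a constant value $\mu$ for $N\geq N^0$.

  Take $N\geq N^0$ and an extremal probe at stage $N$ with $\mu$ integer coordinates. Use Lemma~\ref{lemma:step}(2) to follow it back, one step at a time, to an extremal probe $z$ at stage $N^0$. No point is replaced by an integer along the way, because $\mu$ is maximal. The successive values of each integer coordinate form a chain, read backwards. By Lemma~\ref{lemma:chains} the integer coordinates of $z$ therefore exceed $\min_vN_v-w$, for a constant $w$. As $N$ is arbitrary, we can make them all as large as we like.

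  Let $J$ be the set of positions of these coordinates, and $j=(z_v)_{v\in J}$. The other coordinates form a point $\xi$ of $W=\prod_{v\notin J}Z_v$. Let $q\colon X\times X\to W$ be the projection. By Serre duality, $\RHom(G_{N^0},\cO_z)$ is dual to the derived fibre at $\xi$ of
  \begin{equation}
    \RR q_*(G_{N^0}\otimes E_j^\vee\otimes\omega_q).
  \end{equation}
  By \eqref{equation:nakayama}, $\xi$ lies in the support of the cohomology sheaf of this complex in degree $t=h_{N^0}(z)$. If the entries of $j$ are large enough, in a way which is independent of $\xi$, then Lemma~\ref{lemma:serre}(1) shows that $\xi=q(z')$ for a point $z'\in\Supp\cH^t(G_{N^0})$. Then $h_{N^0}(z')\geq t$ and $c(z')\leq c(z)$, so $z'$ is extremal.
\end{proof}

\begin{proposition}
  \label{proposition:diagonal}
  There is a point $x\in X$ such that the probe $(x,x)$ is extremal at all sufficiently large stages.
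\end{proposition}

\begin{proof}
  Let $z$ be an extremal probe at a stage $N^0$ which consists of points. Suppose that $z_v\neq z_{v+s}$ for some $v\leq s$, and put $y=z_{v+s}\in Z_v$. We will show that $z[y]$ is extremal at a later stage. Doing this at most $s$ times, and then applying Lemma~\ref{lemma:step}(1), proves the proposition.

  Let $F\in\Db(Z_v)$ be the restriction of $G_{N^0}$ to the copy of $Z_v$ through $z$, and put $t=h_{N^0}(z)=\lambda+c(z)$. For every point $y'\in Z_v$ we have $c(z[y'])\leq c(z)$, and hence $h_{N^0}(z[y'])\leq t$. By \eqref{equation:nakayama} the top cohomology sheaf of $F$ is therefore $\cH=\cH^t(F)\neq0$. Moreover
  \begin{equation}
    h_{N^0}(z[y])\leq\lambda+c(z[y])=t-(d_v-1)<t,
  \end{equation}
  so $y\notin\Supp\cH$.

  Choose $j\gg N^0_v$. By Serre duality and Serre vanishing, composition with $F\to\cH[-t]$ gives an isomorphism
  \begin{equation}
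    0\neq\Ext^{d_v}(\cH,E_{v,j})\cong\Hom^{d_v-t}(F,E_{v,j})\cong\Hom^{-t}(G_{N^0},\cO_{z[j]}).
  \end{equation}
  Let $\gamma$ be a non-zero element. As $c(z[j])=c(z)$, the probe $z[j]$ is extremal at stage $N^0$. Let $e\colon E_{v,j}\to\cO_y$ be a non-zero map. Then $e\circ\gamma=0$, because $\Ext^\bullet(\cH,\cO_y)=0$.

  Let $N$ and $N'$ be the stages obtained from $N^0$ by raising the $v$th coordinate to $j-1$ and to $j$. By Lemma~\ref{lemma:step}(1), $\gamma$ remains non-zero at stage $N$. So in the triangle \eqref{equation:step} for the probe $z[y]$, the class $\gamma\otimes e$ is a non-zero element of degree $d_v-t$ in the kernel of the first map. It follows that
  \begin{equation}
    h_{N'}(z[y])\geq t-d_v+1=\lambda+c(z[y]),
  \end{equation}
  which means that $z[y]$ is extremal at stage $N'$.
\end{proof}

\subsection{The lowest degree}
\label{subsection:lowest-degree}
We now drop the assumption that $\lambda$ is finite. The cost function was chosen so as to make the following estimate hold.

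\begin{proposition}
  \label{proposition:vanishing}
  Fix $n\geq1$ and put $N=N(n)$. For $m\gg0$, the source and the cone of $\rho_{n,m}$ have no cohomology in degrees less than $d-\lambda_N$.
\end{proposition}

\begin{proof}
  By \eqref{equation:middle} and Lemma~\ref{lemma:expansion}, it suffices to prove the bound for the complexes
  \begin{equation}
    \label{equation:piece}
    \RHom\bigl(A_n,E_j\boxtimes\RR p_{I,*}(E_k^\vee\otimes B^n\otimes\omega^{-m})\bigr)[|I|],
  \end{equation}
  where $nr_u<j_u\leq k_u\leq(m-n+1)r_u$ for $u\in I$. We allow $I=\emptyset$, which gives the source of $\rho_{n,m}$.

  Put $k'_u=(m+1)r_u+1-k_u$. Then $k'_u>nr_u$, and $E_{u,k_u}^\vee\otimes\omega_{X_u}^{-m}\cong E_{u+s,k'_u}$. Write $E'_{k'}$ for the external product of these bundles. Let $W=\prod_{u\notin I}X_u$. Embed $X_I\times X_I\times W$ in $X\times X$ using the diagonal of $W$, and let $q$ be its projection to $W$. By the K\"unneth formula, \eqref{equation:piece} is isomorphic to
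  \begin{equation}
    \RR\Gamma(W,U\otimes\omega_W^{-m})[|I|],
    \qquad
    U=\RR q_*\bigl(G_N^\vee|_{X_I\times X_I\times W}\otimes(E_j\boxtimes E'_{k'})\bigr).
  \end{equation}

  For $\xi\in W$ let $z$ be the probe at stage $N$ with coordinates $(j,\xi)$ in the first copy of $X$ and $(k',\xi)$ in the second. Its cost is $d_I-|I|$, and $U|_\xi\cong\RHom(G_N,\cO_z)[-2d_I]$. Hence
  \begin{equation}
    \inf U|_\xi\geq2d_I-\lambda_N-c(z)=d_I+|I|-\lambda_N.
  \end{equation}
  As this holds for every $\xi$, the complex $U^\vee$ has no cohomology sheaves in degrees greater than $\lambda_N-d_I-|I|$.

  By Grothendieck duality,
  \begin{equation}
    U^\vee\cong\RR q_*\bigl(G_N|_{X_I\times X_I\times W}\otimes(E_j\boxtimes E'_{k'})^\vee\otimes\omega_q\bigr)[2d_I].
  \end{equation}
  All entries of $j$ and $k'$ are positive. So the argument of $\RR q_*$ is one of finitely many fixed complexes, twisted by non-negative powers of the canonical bundles of the factors of $X_I\times X_I$. By Lemma~\ref{lemma:serre}(2) there is an $m_0$, independent of $I$, $j$ and $k'$, such that $\RR\Gamma(W,U^\vee\otimes\omega_W^{m+1})$ lies in degrees at most $\lambda_N-d_I-|I|$ for $m\geq m_0$. By Serre duality on $W$, \eqref{equation:piece} then lies in degrees at least $\dim W+d_I-\lambda_N=d-\lambda_N$.
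\end{proof}

\begin{proof}[Proof of Theorem~\ref{theorem:asymptotics}]
  For $x\in X$ put $a_n(x)=\inf\RHom(A_n,\cO_x)$ and $b_n(x)=\inf\RHom(\cO_x,B^n)$. The probe $(x,x)$ has cost zero, so Serre duality gives
  \begin{equation}
    \label{equation:diagonal-height}
    d-a_n(x)-b_n(x)=h_{N(n)}(x,x)\leq\lambda_{N(n)}.
  \end{equation}

  If $\lambda=-\infty$, then Proposition~\ref{proposition:vanishing} shows that the limit in (1) is $\infty$. Otherwise take $n$ with $\lambda_{N(n)}=\lambda$. For $m\gg0$, Proposition~\ref{proposition:vanishing} shows that $\inf\RHom(A,T^mB)\geq d-\lambda$, and that $\rho_{n,m}$ is injective in degree $d-\lambda$. By Proposition~\ref{proposition:diagonal} we can increase $n$ so that equality holds in \eqref{equation:diagonal-height} for some $x$. Then the source of $\rho_{n,m}$ is non-zero in degree $d-\lambda$ for $m\gg0$, by Lemma~\ref{lemma:composition}. This proves (1), with
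  \begin{equation}
    \nu(A,B)=d-\lambda.
  \end{equation}

  By \eqref{equation:point-pairings} and (1), the sequences $a_n(x)$ and $b_n(x)$ converge to $\nu(A,P_x)$ and $\nu(P_x,B)$. Passing to the limit in \eqref{equation:diagonal-height} gives $\nu(A,B)\leq\nu(A,P_x)+\nu(P_x,B)$ for every $x$. If $\lambda=-\infty$ both sides are infinite, and if not, equality holds at the point given by Proposition~\ref{proposition:diagonal}. This proves (2).

  In (3) we have $a_n(x)=a$, $b_n(x)=b$ and $\lambda_{N(n)}=\lambda=d-a-b$ for $n\gg0$. The claim now follows from Lemma~\ref{lemma:composition} and the injectivity of $\rho_{n,m}$ in degree $d-\lambda$.
\end{proof}

\section{Reconstruction}
\label{section:reconstruction}
We now turn to Theorem~\ref{theorem:A}. Let $Y$ be a second product of varieties with sparse collections, and identify $\cA_Y$ with $\cA=\cA_X$ by a $\mathbb{C}$-linear exact equivalence. Such an equivalence commutes with Serre functors. For $y\in Y$ we write $Q_y\in\cA$ for the projection of $\cO_y$.

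\begin{lemma}
  \label{lemma:dimension}
  We have $\dim X=\dim Y$. Hence $X$ and $Y$ define the same functor $T$ and the same function $\nu$.
\end{lemma}

\begin{proof}
  Put $\delta=\dim Y-\dim X$, so that the functor defined by $Y$ is $T[\delta]$. By Corollary~\ref{corollary:points} we have $\inf\RHom(P_x,T^mP_x[m\delta])=-m\delta$. This is bounded below by Theorem~\ref{theorem:asymptotics}(1) for $Y$, so $\delta\leq0$. By symmetry $\delta=0$.
\end{proof}

\begin{proposition}
  \label{proposition:matching}
  There is an injective map of sets $\sigma\colon Y\to X$ such that
  \begin{equation}
    \label{equation:matching}
    \nu(Q_y,P_{\sigma(y)})+\nu(P_{\sigma(y)},Q_y)=0
  \end{equation}
  for all $y\in Y$.
\end{proposition}

\begin{proof}
  Corollary~\ref{corollary:points} for $Y$ gives $\nu(Q_y,Q_y)=0$, and $\nu(Q_y,Q_{y'})\geq1$ for $y\neq y'$. By Theorem~\ref{theorem:asymptotics}(2) for $X$, the first equality yields a point $\sigma(y)$ satisfying \eqref{equation:matching}. If $\sigma(y)=\sigma(y')=x$, then the same theorem gives
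  \begin{equation}
    \begin{aligned}
      \nu(Q_y,Q_{y'})+\nu(Q_{y'},Q_y)
      &\leq\nu(Q_y,P_x)+\nu(P_x,Q_{y'})\\
      &\qquad+\nu(Q_{y'},P_x)+\nu(P_x,Q_y)=0,
    \end{aligned}
  \end{equation}
  and so $y=y'$.
\end{proof}

It remains to see that $\sigma$ is algebraic. Choose $a\geq a_0$ as in Corollary~\ref{corollary:points}, and $b>0$ such that $\omega_X^b$ is very ample. A basis $f_0,\ldots,f_l$ of $\HH^0(X,\omega_X^b)$ gives an embedding $\varphi\colon X\hookrightarrow\mathbb{P}^l$. It also gives morphisms
\begin{equation}
  f_i\colon A\to A',\qquad A=\sL_0(\omega_X^a),\quad A'=\sL_0(\omega_X^{a+b})
\end{equation}
in $\cA$. By Corollary~\ref{corollary:points} we have $\nu(A,P_x)=\nu(A',P_x)=0$ for all $x\in X$. For every $m\geq0$ the maps
\begin{equation}
  \label{equation:lines}
  f_i^*\colon\Hom(A',T^mP_x)\to\Hom(A,T^mP_x)
\end{equation}
are maps between one-dimensional spaces, and $[f_0^*:\ldots:f_l^*]=\varphi(x)$.

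We now regard $A$ and $A'$ as complexes on $Y$. For the rest of this section $A_n,A'_n\in\Db(Y)$ denote their mutations through the helices of $Y$.

\begin{lemma}
  \label{lemma:ratios}
  For every $y\in Y$ there are integers $e(y)$ and $n(y)$ with the following property. For $n\geq n(y)$, the complexes $\RHom(A'_n,\cO_y)$ and $\RHom(A_n,\cO_y)$ both have their lowest cohomology in degree $e(y)$, it is one-dimensional, and the maps $f_i^*$ between these two lines satisfy $[f_0^*:\ldots:f_l^*]=\varphi(\sigma(y))$.
\end{lemma}

\begin{proof}
  Put $x=\sigma(y)$ and $e=e(y)=\nu(P_x,Q_y)=-\nu(Q_y,P_x)$. Theorem~\ref{theorem:asymptotics}(2), first for $X$ and then for $Y$, gives
  \begin{equation}
    \begin{aligned}
      \nu(A,Q_y)&\leq\nu(A,P_x)+\nu(P_x,Q_y)=e,\\
      0=\nu(A,P_x)&\leq\nu(A,Q_y)+\nu(Q_y,P_x)=\nu(A,Q_y)-e.
    \end{aligned}
  \end{equation}
  So $\nu(A,Q_y)=e$, and $y$ attains the minimum which computes $\nu(A,P_x)$ on $Y$. The same holds for $A'$. By \eqref{equation:point-pairings}, the two complexes in the statement have lowest degree $e$ for $n\gg0$.

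  Apply Theorem~\ref{theorem:asymptotics}(3) on $Y$ to the pairs $(A,P_x)$ and $(A',P_x)$, with the same $n$, $m$ and $\beta$. We obtain injections
  \begin{equation}
    \begin{aligned}
      \Hom^e(A_n,\cO_y)&\hookrightarrow\Hom(A,T^mP_x),\\
      \Hom^e(A'_n,\cO_y)&\hookrightarrow\Hom(A',T^mP_x),
    \end{aligned}
  \end{equation}
  which commute with the $f_i^*$ by naturality. Their sources are non-zero and their targets are one-dimensional, so they are isomorphisms. We conclude by \eqref{equation:lines}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theorem:A}]
  Let $Y_n\subset Y$ be the dense open subset on which all cohomology sheaves of $A_n$ and $A'_n$ are locally free, and put $Y_\infty=\bigcap_nY_n$. As $\mathbb{C}$ is uncountable, $Y_\infty$ is not contained in a countable union of proper closed subsets. Hence there is an $n_0$ for which
  \begin{equation}
    \Sigma=\{y\in Y_\infty\mid n(y)\leq n_0\}
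  \end{equation}
  is Zariski dense in $Y$.

  Let $n\geq n_0$, and apply Lemma~\ref{lemma:ratios} and \eqref{equation:nakayama} at a point of $\Sigma$. We find that the top cohomology sheaves of $A_n|_{Y_n}$ and $A'_n|_{Y_n}$ are line bundles in the same degree, and that the maps between them induced by the $f_i$ are not all zero. These maps define a rational map $g_n\colon Y\dashrightarrow\mathbb{P}^l$. By Lemma~\ref{lemma:ratios}, $g_n$ is defined at every $y\in Y_\infty$ with $n(y)\leq n$, and has value $\varphi(\sigma(y))$ there.

  In particular all the $g_n$ agree on $\Sigma$, so they are a single rational map $g$. Letting $n$ grow, we get $g=\varphi\circ\sigma$ on all of $Y_\infty$. Thus $g$ is a rational map from $Y$ to $\varphi(X)\cong X$ which is injective on $Y_\infty$, by Proposition~\ref{proposition:matching}.

  The fibre of $g$ through a very general point is not contained in any of the closed sets $Y\setminus Y_n$ near that point, so it cannot have positive dimension there. Hence $g$ is generically finite, and it is dominant by Lemma~\ref{lemma:dimension}. Its fibre over a very general point of $X$ lies in $Y_\infty$, so $g$ has degree one.

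  Therefore $X$ and $Y$ are birational, and have isomorphic canonical rings. Since both canonical bundles are ample, $X\cong Y$.
\end{proof}

\begin{remark}
  Suppose that $s=1$ and that the collection consists of $\cO_X$ alone. Then $P_x=\mathcal{I}_x[1]$, where $\mathcal{I}_x$ is the ideal sheaf of $x$. The expansion of Lemma~\ref{lemma:expansion} shows that $\Hom^{d-1}(P_{x'},T^mP_x)$ has dimension $m+1$ for $x'\neq x$. So the objects $T^mP_x$ are pairwise non-isomorphic, and the criterion of \cite{BO} cannot be applied to them.
\end{remark}

\begin{remark}
  Formula \eqref{equation:min-formula} has the same shape as the formula expressing the Peierls barrier through the Aubry set in weak KAM theory \cite{Fathi}. The proof of Proposition~\ref{proposition:matching} is modelled on the way static classes are singled out there.
\end{remark}

\section{Torelli theorems for phantoms and quasi-phantoms}
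\label{section:applications}
To apply Theorem~\ref{theorem:A} we need a way of recognising sparse collections. The following criterion is in the spirit of the computations in \cite[\S5]{Kuz}. We use additive notation for numerical classes of line bundles.

\begin{lemma}
  \label{lemma:criterion}
  Let $Z$ be smooth and projective of dimension $d\geq2$, with ample canonical class $K$. Let $E_1,\ldots,E_r$ be an exceptional collection of line bundles such that
  \begin{enumerate}
    \item $E_1\cdot K^{d-1}\geq\ldots\geq E_r\cdot K^{d-1}$;
    \item $K+E_i-E_j$ is nef and big whenever $1\leq j<i\leq r$.
  \end{enumerate}
  Then the collection is sparse.
\end{lemma}

\begin{proof}
  Up to periodicity, a pair in the helix in increasing order is of the form $(E_i,E_{j+mr})$ with $1\leq i,j\leq r$, where $m\geq0$ if $j>i$, and $m\geq1$ if $j\leq i$. Its $\Ext$-groups are the cohomology groups of $M=E_i^{-1}\otimes E_j\otimes\omega_Z^{-m}$.

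  If $j\leq i$, then $M^{-1}$ is nef and big, so $\HH^0(Z,M)=\HH^1(Z,M)=0$ by Kawamata--Viehweg vanishing. If $j>i$, then $M\cdot K^{d-1}\leq0$. A non-zero section would force $m=0$ and $E_i\cong E_j$, which is impossible in an exceptional collection. So there are no forward morphisms. Moreover the residues in $\{1,\ldots,r\}$ strictly increase along a chain, so that every chain is finite.
\end{proof}

For $r=1$ both conditions are empty, and Theorem~\ref{theorem:A} gives part (1) of Theorem~\ref{theorem:C}.

\subsection{Dimension 2}
Part (1) applies to every surface with ample canonical bundle and $p_g=q=0$. For instance, the 100 fake projective planes \cite{CS} give 100 pairwise inequivalent categories $\cO_S^\perp$. We now pass to collections of maximal length.

\begin{example}
  \label{example:burniat}
  A primary Burniat surface $S$ is a $(\mathbb{Z}/2)^2$-cover $\pi$ of the del Pezzo surface of degree~6. By \cite[\S2]{AO}, the map $\frac12\pi^*$ identifies the two N\'eron--Severi lattices modulo torsion, and sends the anticanonical class to the ample class $K_S$. It preserves nefness and bigness, because $\pi$ is finite.

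  Let $h_1,h_2$ be the images of the classes of the two contractions to $\mathbb{P}^2$, and $f_1,f_2,f_3$ those of the three conic bundles. Then
  \begin{equation}
    K_S\equiv h_1+h_2\equiv f_1+f_2+f_3.
  \end{equation}
  Both exceptional collections in \cite[\S4]{AO} have numerical classes $h_1,h_2,f_1,f_2,f_3,0$, up to the numbering of the $h_i$ and the $f_i$. Their canonical degrees are $3,3,2,2,2,0$. Every $E_i$ is nef, and for $j\leq5$ the class $K_S-E_j$ is either some $h_k$ or a sum of two different $f_k$, so it is nef and big. Lemma~\ref{lemma:criterion} shows that these collections are sparse.
\end{example}

Together with Theorem~\ref{theorem:A} this proves part (2) of Theorem~\ref{theorem:C}. In particular the gluing functor is not needed to recover a Burniat surface.

\begin{example}
  \label{example:beauville}
  Let $V$ be the Beauville surface studied in \cite{GS}. In the notation used there $\omega_V=\mathcal{K}(2,2)$, the bundle $\mathcal{K}(a,b)$ is ample for $a,b>0$, and
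  \begin{equation}
    \cO,\quad\mathcal{K}(-1,0),\quad\mathcal{K}(0,-1),\quad\mathcal{K}(-1,-1)
  \end{equation}
  is an exceptional collection \cite[theorem~3.5]{GS}. We denote its orthogonal by $\cA_V$. The canonical degrees are $0,-2,-2,-4$, and the classes $K_V+E_i-E_j$ with $j<i$ are of type $(1,1)$, $(1,2)$, $(2,1)$ or $(3,1)$. Hence the collection is sparse.
\end{example}

\begin{example}
  On a fake projective plane with automorphism group of order 21 there is an exceptional collection $\cO,\cO(-1),\cO(-2)$, where $\cO(3)\cong\omega$ \cite{GKMS}. It is sparse by Lemma~\ref{lemma:criterion}. So the resulting quasi-phantoms distinguish these surfaces from each other, and from those in the previous examples.
\end{example}

\subsection{Dimension 4}
Let $S$ and $V$ be surfaces with $p_g=q=0$ which satisfy Bloch's conjecture, carry exceptional collections of maximal length, and whose Picard groups have torsion subgroups of coprime orders. Gorchinskiy and Orlov prove that the external product of the two orthogonals is a phantom in $\Db(S\times V)$ \cite[theorem~1.12]{GO}. As they point out, this applies to a primary Burniat surface and the Beauville surface.

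\begin{proof}[Proof of Theorem~\ref{theorem:C}(3)]
  By Examples~\ref{example:burniat} and~\ref{example:beauville}, the product case of Theorem~\ref{theorem:A} applies and gives $S\times V\cong S'\times V$. A smooth projective factor with trivial Albanese variety can be cancelled from an isomorphism of products of compact complex manifolds \cite{Fujita}. As $q(V)=0$, we obtain $S\cong S'$.
\end{proof}

\begin{corollary}
  The moduli space of primary Burniat surfaces parametrises a 4-dimensional family of pairwise inequivalent phantom categories.
\end{corollary}

\begin{remark}
  \label{remark:limits}
  Theorem~\ref{theorem:A} does not apply to the phantoms of \cite{BGKS}, since determinantal Barlow surfaces contain $(-2)$-curves. Nor does it apply to Krah's phantom on a rational surface, for which the Torelli question is posed in \cite[problem~22]{Report}. We have not checked whether the classical Godeaux surface has a sparse collection of maximal length.

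  The finiteness of chains is used only in Lemma~\ref{lemma:point-probe}. It fails for the second helix on the Beauville surface, where $\Ext^1(E_j,E_{j+1})\neq0$ for all $j$ \cite[\S3]{GS}. We do not know whether Theorem~\ref{theorem:A} remains true without it.
\end{remark}

\end{document}
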